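# Tight Coreset Bounds for $k$-Means in Fixed Dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, up to a constant factor, the worst-case size of a $(k,\varepsilon)$-coreset for $k$-means in $\mathbb R^d$, for every fixed $d\ge3$ and all $k\ge\log(1/\varepsilon)$. The size is
$$\Theta\Bigl(k\,\bigl(\varepsilon^{-2}\log(1/\varepsilon)\bigr)^{d/(d+3)}\Bigr).$$
The logarithm is necessary even if the coreset may use points outside the input. For $k$-median the same upper bound holds, and a slightly smaller power of the logarithm is necessary.

For fewer centers, the logarithm can be replaced by a polynomial in $k$. This gives the optimal size $\Theta(\varepsilon^{-2d/(d+3)})$ for both problems and every sufficiently large constant $k$.

## 1 Introduction

In $k$-median and $k$-means clustering, each input point pays its distance, or its squared distance, to the nearest of $k$ centers. A $(k,\varepsilon)$-coreset is a weighted set on which every choice of centers has the same price as on the input, up to a factor $1\pm\varepsilon$. We study how small such a set can be when the dimension is a constant.

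Throughout, $d\ge3$ is fixed, $0<\varepsilon\le1/2$, and
$$L=\log_2(1/\varepsilon),\qquad \Phi(\lambda)=k\,(\lambda/\varepsilon^2)^{d/(d+3)}.$$

| Problem | Range | Previous results | Our lower bound | Our upper bound |
|---|---|---|---|---|
| $k$-means | $k\ge L$ | $\Omega(k/\varepsilon)$, $\tilde O(k/\varepsilon^2)$ | $\Omega(\Phi(L))$ | $O(\Phi(L))$ |
| $k$-median | $k\ge L$ | same | $\Omega(\Phi(L^{(d-1)/(d+1)}))$ | $O(\Phi(L))$ |
| $k$-means | $k_0\le k\le L$ | same | $\Omega(\Phi(k))$ | $O(\Phi(\min\{L,k^*\}))$ |
| $k$-median | $k_0\le k\le L$ | same | $\Omega(\Phi(k^{(d-1)/(d+1)}))$ | $O(\Phi(\min\{L,k^*\}))$ |

*Table 1. Coreset sizes (Theorems 3.7, 4.7 and 5.2). The constant $k_0$ depends only on $d$. Here $k^*=k\log k$ for $d\le4$, and $k^*=k^2\log^2k$ otherwise.*

**Upper bounds.** Har-Peled and Mazumdar [HM04] obtained coresets of size $O(k\varepsilon^{-d}\log n)$ for $n$ points by snapping them to exponential grids. Har-Peled and Kushal [HK07] removed the dependence on $n$. Sampling later gave $\tilde O(k/\varepsilon^2)$ in fixed dimension [FL11, CSS21]. In unrestricted dimension, the optimal size is now known up to polylogarithmic factors [HHLX26]. A recent preprint [Pre26] applies polytope approximation to low-dimensional clustering. Its full text was not available to us, and Table 1 does not reflect it.

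**Lower bounds.** Huang et al. [HHHW23] proved a bound of $\Omega(k/\varepsilon)$ for $k\ge2$, and asked for the optimal size in small dimension. Afshani and Schwiegelshohn [AS24] showed that it is $\tilde\Theta(\varepsilon^{-d/(d+1)})$ for a single median.

**Zonoids.** For two centers, the $k$-means price of a point is a quadratic minus the absolute value of an affine function. Sparsifying sums of such absolute values is the problem of approximating zonoids by zonotopes. There the optimal size is $\Theta(\varepsilon^{-2d/(d+3)})$, with no logarithm [BLM89, Mat96, Sie25]; see also [Li26]. This suggests $\Theta(k\varepsilon^{-2d/(d+3)})$ as the answer for clustering.

**Our Results.** The suggested bound is false, for both problems and every $d\ge3$. For $k$-means with $k\ge L$, we find the exact missing factor. In $\mathbb R^3$, for example, the optimal size is $\Theta(k\varepsilon^{-1}\sqrt{\log(1/\varepsilon)})$. For $d\in\{3,4\}$, our $k$-means bounds match within a factor $(\log k)^{d/(d+3)}$ in the remaining range $k_0\le k\le L$. For $k$-median with $k\ge L$, a gap of $L^{2d/((d+1)(d+3))}\le L^{1/4}$ remains.

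The lower bound starts from the classical fact that $t$ centers on each of two skew lines have about $t^2$ Voronoi facets. A small coreset errs slightly along a typical facet, and ordinarily these errors would mostly cancel. But if $t$ is a small multiple of $L$, each center has $2^{t+1}$ nearby positions with different errors. This is enough freedom to align the errors on its $t$ facets.

Several tools are borrowed. The upper bounds follow the scheme of repeated partial coloring used for zonoids [Mat96, Sie25], with the random walk of Lovett and Meka [LM15]. The radii and anchors are those of Mettu and Plaxton [MP03]. Lemma 3.3 combines the minimax theorem with the polytope approximation argument of Dudley [Dud74], written in Minty's coordinates [Min62]. Averaging over similarities in Lemma 4.3 is Beck's Fourier method [BC87].

Section 2 fixes notation. Section 3 proves the general upper bound, and Section 4 the lower bounds. Section 5 treats few centers, and Section 6 lists open problems.

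## 2 Preliminaries

All constants depend only on $d$. We set $z=1$ for $k$-median and $z=2$ for $k$-means.

**Definition 2.1 (Clustering).** A *weighted set* is a finite set $P\subset\mathbb R^d$ with positive real weights $w_p$. We also view it as a measure. A *query* is a nonempty set $C$ of at most $k$ points. Put $\phi_c(x)=\|x-c\|^z$ and $f_C=\min_{c\in C}\phi_c$. The *price* of $C$ on $P$ is $\sum_pw_pf_C(p)$.

**Definition 2.2 (Coreset).** A weighted set is a *$(k,\varepsilon)$-coreset* of $P$ if the price of every query on it is within a factor $1\pm\varepsilon$ of its price on $P$.

**Remark 2.3.** Our coresets are subsets of the input, while the lower bounds allow arbitrary points. The hard inputs can be made unweighted: scale and round the weights, and replace each point by nearby copies.

We use four standard facts.

* **(F1)** Let $w$ be uniform in $[1,2]^N$ and let $\Psi$ be $\ell$-Lipschitz. Then $\Pr[\Psi(w)\le\mathbb E\Psi-a]\le e^{-a^2/\ell^2}$ for $a>0$ [Led01].
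* **(F2)** For the same $w$ and a vector $a\neq0$, the density of $\langle a,w\rangle$ is at most $\sqrt2/\|a\|$ [Bal86].
* **(F3)** For $W\ge1$, the ball of radius $W$ in $C^{2d}([0,1]^d)$ has a $1$-net of size $e^{O(\sqrt W)}$ in the uniform norm [KT59].
* **(F4)** Suppose the subgraphs of a class of functions are given by a fixed Boolean formula with $O(j)$ real parameters and $(2j)^{O(1)}$ polynomial inequalities of bounded degree. Then the class has pseudo-dimension $\nu=O(j\log2j)$ [GJ95]. In $L_2$ of any finite measure, its members bounded in absolute value by a function $E$ have an $\eta\|E\|$-net of size $(2/\eta)^{O(\nu)}$, for $0<\eta<1$ [VW96, Theorem 2.6.7].

## 3 Coresets from Partial Coloring

We shrink the input in rounds. Let $P$ have $n=mk$ points, where $m$ exceeds a large constant, and let $k\tau$ be its optimal price. Write the price of a query as $K\tau$, so that $K\ge k$. Put
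$$\sigma=\tau\, m^{-(d+3)/(2d)}\ \ge\ \tau/m .$$

**Observation 3.1.** *Suppose every such $P$ can be reweighted so that $\Omega(n)$ weights vanish and every price changes by $O(\sqrt\lambda\,\sigma K)$. If $\lambda=\log m$, there are coresets of size $O(\Phi(L))$. If $\lambda\ge1$ depends only on $k$, there are coresets of size $O(\Phi(\lambda))$.*

Indeed, a round has relative error $O(\sqrt\lambda\,m^{-(d+3)/(2d)})$. Since $m$ decreases geometrically, the last round dominates the sum of the errors.

### 3.1 The construction

#### 3.1.1 Cells

Let $\rho(x)$ be the smallest $r$ such that the closed ball of radius $r$ around $x$ has weight at least $\tau/r^z$. This function is positive and $1$-Lipschitz.

Consider the maximal half-open dyadic cubes $Q$ whose diameter $s_Q$ and center $o_Q$ satisfy $s_Q\le\rho(o_Q)/5$. Those that meet $P$ are the *cells*. Maximality gives $4s_Q\le\rho\le11s_Q$ on $Q$. A point within $2s_Q$ of $Q$ has $\rho=\Theta(s_Q)$, so any point is this close to only $O(1)$ cells.

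The *mass* of $p\in P\cap Q$ is $\mu_p=w_ps_Q^z$. We often work in *local units*, in which $s_Q=1$ and the weights become the masses.

Scan $P$ by increasing $\rho$, and declare $p$ an *anchor* unless an earlier anchor lies within $4\rho(p)$ of it. The balls of radius $2\rho(a)$ around the anchors $a$ are disjoint. Each cell $Q$ has an anchor $a_Q$ that is within $45s_Q$ of all its points and satisfies $\rho(a_Q)\le11s_Q$.

**Lemma 3.2.** *(i) Each cell has mass at most $\tau$, and the total mass is $O(k\tau)$.*

*(ii) For every query, $\sum_a(1+d(a,C)/\rho(a))^z=O(K)$. In particular, there are $O(k)$ anchors.*

*Proof.* (i) The first claim holds because $s_Q<\rho$ on $Q$. For the second, let $c$ serve $p$ in an optimal solution. If $\|p-c\|\ge\rho(c)/2$, then $\rho(p)\le3\|p-c\|$, and the price of $p$ pays for its mass. The other points served by $c$ have $\rho(p)\le3\rho(c)/2$ and total weight at most $\tau(2/\rho(c))^z$. Their mass is $O(\tau)$.

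(ii) At most $k$ anchors have $d(a,C)\le2\rho(a)$. For any other anchor, its ball of radius $\rho(a)$ pays at least $\tau\,(d(a,C)/(2\rho(a)))^z$. ∎

#### 3.1.2 Groups

A point is *light* if its mass is at most four times the average in $P$, and at most four times the average in its cell. At least $n/2$ points are light.

For a cell with $N$ light points, write $h=N^{-1/d}$. Each of these points has mass $O(\tau/\max\{m,N\})$. Since $d\ge3$, this gives
$$\mu_p^2\,Nh^3=O(\sigma^2).\tag{1}$$
The cell is *dense* if $N\ge2d+6$, and *sparse* otherwise.

Suppose first that at least $n/4$ light points lie in sparse cells. Pair them arbitrarily. In each pair choose numbers $x_p\in[-1,1]$, one of them $-1$, with $\sum x_pw_p\phi_{a_Q}(p)=0$, where $Q$ is the cell of $p$. The new weights are $w_p(1+x_p)$. We call this the *sparse case*.

Otherwise, at least $n/4$ light points lie in dense cells, and we use the next lemma. A map $F$ is *monotone* if $\langle p-q,F(p)-F(q)\rangle\ge0$ for all $p,q$. Subgradients of a convex function form such a map.

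**Lemma 3.3.** *Let $X$ be the light points of a dense cell, in local units. There are weights $\pi_G\ge0$ on subsets $G\subset X$ of size $d+3$ and diameter $O(h)$ with the following properties. The subsets containing any one point have total weight at most $1$, and $\sum_G\pi_G\ge N/(2d+6)$. Moreover, every monotone $F:X\to[-1,1]^d$ satisfies*
$$\sum_G\pi_G\sum_{p,q\in G}\langle p-q,F(p)-F(q)\rangle=O(Nh^2).$$

*Proof.* The expression is bilinear, and both $\pi$ and $F$ range over polytopes. By the minimax theorem, it suffices to find $\pi$ for a single $F$.

The points $p+F(p)$ lie in a cube of constant size. Divide it into at most $N/(2d+6)$ boxes of diameter $O(h)$. Within each box form disjoint subsets of size $d+3$, and give them weight $1$. At most $N/2$ points are left over. For $p,q$ in one subset,
$$\|p-q\|^2+2\langle p-q,F(p)-F(q)\rangle\le\|p+F(p)-q-F(q)\|^2=O(h^2),$$
and both terms on the left are nonnegative. ∎

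Call these subsets *groups*. For a group $G$ in $Q$, choose a unit vector $v_G\in\mathbb R^P$, supported on $G$, such that $\sum_pv_G(p)w_p\psi(p)=0$ whenever $\psi$ is affine or equals $\phi_{a_Q}$. This imposes only $d+2$ equations.

Fix a base point $q\in G$. The *segments* of $G$ are $e=qp$ for the other points $p\in G$, and we put $\pi_e=\pi_G$. Given coefficients $\xi=(\xi_G)$ and a function $R$ on segments, define
$$x=\sum_G\xi_G\sqrt{\pi_G}\,v_G,\qquad \Xi(R)=\sum_G\xi_G\sqrt{\pi_G}\sum_{e=qp\text{ of }G}v_G(p)w_pR(e),$$
$$\|R\|^2=\sum_{e=qp}\pi_ew_p^2R(e)^2 .$$
As a linear form in $\xi$, the quantity $\Xi(R)$ has norm at most $\|R\|$.

#### 3.1.3 The random walk

**Lemma 3.4.** *Let $\mathcal R$ be a countable family of functions on segments, with thresholds $\lambda_R\ge1$ such that $\sum_Re^{-\lambda_R^2}\le n$. There is a $\xi$ for which $x\in[-1,1]^P$, $\Omega(n)$ coordinates of $x$ are at most $-1+1/m$, and $|\Xi(R)|=O(\lambda_R\|R\|)$ for all $R\in\mathcal R$.*

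*Proof.* Write $x=V\xi$. Since $\sum_G\pi_G\langle v_G,y\rangle^2\le\|y\|^2$ for all $y$, the operator norm of $V$ is at most $1$. Its squared Frobenius norm is $\sum\pi_G\ge\beta n$, where $\beta=1/(8d+24)$.

Call $x_p$ *stuck* if $|x_p|\ge1-1/m$, and call $\Xi(R)$ stuck if $|\Xi(R)|>c_1\lambda_R\|R\|$. Start at $\xi=0$ and take $2/(\beta\gamma^2)$ steps of the form $\gamma\Pi\zeta$. Here $\zeta$ is a fresh random sign vector, and $\Pi$ projects orthogonally onto the directions that change nothing stuck. Choose $\gamma$ so that each step has length at most $1/m$. Then the claimed bounds on $|x_p|$ and $|\Xi(R)|$ always hold.

With $j$ quantities stuck, a step increases $\|x\|^2$ in expectation by $\gamma^2\|V\Pi\|_F^2\ge\gamma^2(\beta n-j)$. As $\|x\|^2\le n$, the expected final number of stuck quantities is at least $\beta n/2$.

Hoeffding's lemma, applied at each step, shows that $\Xi(R)$ ends up stuck with probability at most $2e^{-\beta c_1^2\lambda_R^2/4}$. For large $c_1$, these probabilities sum to at most $\beta n/4$. So some outcome has at least $\beta n/4$ stuck coordinates. Replace $\xi$ by $-\xi$ if necessary. ∎

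The new weights are $w_p(1+x_p)$, except that we delete the points with $1+x_p\le1/m$. The deletion changes a price by at most $K\tau/m\le\sigma K$.

### 3.2 Proof of Correctness

It remains to bound $\mathcal E(C)=\sum_px_pw_pf_C(p)$. By continuity, we may assume that $C$ is in general position with respect to the points and segments. For a cell $Q$, define the following in local units:

* $\Lambda_Q=1+d(a_Q,C)$;
* $t_Q$ is the number of centers within distance $1$ of $Q$;
* $\theta_Q$ is the largest distance from $a_Q$ to a center, among those that are at most $100$ (and $0$ if there are none).

The cell is *quiet* if $\Lambda_Q\le2$, $\theta_Q\le1$ and $d(a_Q,Q)\ge2$. Put $\alpha_Q=\theta_Q$ for quiet cells, and $\alpha_Q=\Lambda_Q^z+t_Q$ for the others.

**Lemma 3.5.** $\sum_Q\alpha_Q=O(K)$.

*Proof.* Order the $O(k)$ centers and anchors farthest-first, and let $r(u)$ be the distance of $u$ from its predecessors. Suppose $\delta=\theta_Qs_Q>0$ is the distance from $a_Q$ to the center $c$. The points with $r(u)>\delta/3$ come within $\delta/3$ of both $a_Q$ and $c$. The later of the two points doing so has $\delta/3<r(u)\le5\delta/3$. Charge $\theta_Q\le3r(u)/s_Q$ to it. The cells charging $u$ have $s_Q=\Omega(r(u))$ and lie within $O(s_Q)$ of $u$, so there are $O(1)$ of each size. Hence $\sum\theta_Q=O(k)$.

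Bounded overlap gives $\sum t_Q=O(k)$. It also shows that only $O(k)$ cells have $d(a_Q,Q)<2s_Q$. So only $O(k)$ cells with $\Lambda_Q\le2$ fail to be quiet.

Finally, the cells with $a_Q=a$ have $s_Q\ge\rho(a)/11$, and there are $O(1)$ of each size. Those with $\Lambda_Q>2$ therefore contribute $O((d(a,C)/\rho(a))^z)$ to $\sum\Lambda_Q^z$. Now apply Lemma 3.2(ii). ∎

On each cell $Q$, let $g=f_C-\phi_{a_Q}$. For a segment $e=qp$, put
$$\operatorname{rem}g(e)=g(p)-g(q)-\langle\nabla g(q),p-q\rangle,$$
with the convention $\nabla\phi_a(a)=0$. Outside the sparse case, the choice of $v_G$ gives $\mathcal E(C)=\Xi(\operatorname{rem}g)$.

**Lemma 3.6.** *In local units, $|g|=O(\alpha_Q)$ on $Q$. Moreover, $\|\operatorname{rem}g\|^2=O(K\sigma^2)$.*

*Proof.* Along with the first claim, we show that $g$ is $O(\Lambda_Q^{z-1})$-Lipschitz on $Q$, and is a difference of two convex $O(\alpha_Q\Lambda_Q^{1-z})$-Lipschitz functions there.

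If $Q$ is quiet, every center serving it is within $91$, and hence within $\theta_Q$, of $a_Q$. As $d(a_Q,Q)\ge2$, the function $g$ is a minimum of functions of $C^2$ norm $O(\theta_Q)$. Subtracting a quadratic of that size makes it concave.

If $Q$ is not quiet, clearly $|g|=O(\Lambda_Q^z)$. For $z=2$, the function $g$ is concave, with gradient $O(\Lambda_Q)$. For $z=1$, it is $2$-Lipschitz. Let $\varphi$ be $\|x-a_Q\|^2$ plus the sum of $\phi_c$ over the $t_Q$ nearby centers. Each $\varphi-\phi_c$, for $c\in C$, is convex on $Q$, and so is their maximum $\varphi-f_C$. Thus $g=\varphi-(\varphi-f_C+\phi_{a_Q})$ is the required difference.

A convex $\varphi$ satisfies $0\le\operatorname{rem}\varphi(e)\le\langle p-q,\nabla\varphi(p)-\nabla\varphi(q)\rangle$. So in a dense cell, Lemma 3.3 gives
$$\sum_e\pi_e|\operatorname{rem}g(e)|=O(\alpha_Q\Lambda_Q^{1-z}Nh^2).$$
Also $|\operatorname{rem}g(e)|=O(\Lambda_Q^{z-1}h)$. By (1), the cell contributes $O(\alpha_Q\sigma^2)$ to $\|\operatorname{rem}g\|^2$. Lemma 3.5 finishes the proof. ∎

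**Theorem 3.7.** *For $k$-median and for $k$-means, every weighted set in $\mathbb R^d$ has a $(k,\varepsilon)$-coreset consisting of $O(\Phi(L))$ of its points.*

*Proof.* In the sparse case, only $O(1)$ weights change in each cell. Hence
$$|\mathcal E(C)|=\Bigl|\sum_p x_pw_pg(p)\Bigr|=O(\tau/m)\sum_Q\alpha_Q=O(\sigma K).$$

In the other case, we divide the queries into few classes. For a center $c$, take a smallest cell $Q$ with $d(c,Q)\le ms_Q$, if one exists. The *type* of $c$ is $Q$, together with the box containing $c$ in a grid of diameter $s_Q/m^2$. There are $nm^{O(1)}$ types. Two queries are *equivalent* if they have the same set of types. Since $n=mk$, there are $e^{O(k\log m)}$ classes.

For $p\in Q$, let $\hat f_C(p)=\min\{f_C(p),(ms_Q)^z\}$. A center does not affect $\hat f_C$ on cells smaller than the cell of its type, and a center without a type does not affect it at all. So for equivalent queries, the values $\hat f(p)$ differ by $O(s_Q^z/m)$. Their weighted total difference is $O(k\tau/m)$.

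If $\hat f_C\ne f_C$ somewhere on $Q$, then $\Lambda_Q\ge m/2$. In local units, $f_C-\hat f_C$ then varies on $Q$ by $O(\Lambda_Q^{z-1})=O(\alpha_Q/m)$. We have $\sum_{p\in Q}x_pw_p=0$, and $Q$ has mass at most $\tau$. So replacing $f_C$ by $\hat f_C$ changes $\mathcal E(C)$ by $O(K\tau/m)$ in total. It follows that equivalent queries satisfy
$$|\mathcal E(C)-\mathcal E(C')|=O(\sigma(K+K')).$$

From each class choose a query whose price is within a factor $2$ of the infimum in that class. Apply Lemma 3.4 to the functions $\operatorname{rem}g$ of these queries, with thresholds $O(\sqrt{k\log m})$. By Lemma 3.6, every query has
$$|\mathcal E(C)|=O\bigl(\sqrt{k\log m}\,\sqrt K\sigma+\sigma K\bigr)=O\bigl(\sqrt{\log m}\,\sigma K\bigr).$$
Observation 3.1 completes the proof. ∎

## 4 The Lower Bound

The notation of Section 3 is not used here. Fix an integer $t\ge1$, a number $D\in[10,10t]$, and $0<h\le c_08^{-t}$. Put
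$$\delta=\frac1{2t},\qquad s=\Gamma h,\qquad Y=\{2s,4s,6s,\dots,2^{t+2}s\},\qquad \varsigma=\frac{D^{z-1}h^{(3-d)/2}}t .$$
Thus $|Y|=2^{t+1}$. The constant $\Gamma$ is large. The constant $c_0$ is then chosen so that $D2^ts$ is a sufficiently small multiple of $\delta^2$.

### 4.1 The queries

Let $u(a,y)=ae_1+(D+y)e_3$ and $v(a)=ae_2-De_3$. The set $B$ of *fixed centers* consists of

* the points $u(2i\delta,0)$ and $v(2i\delta)$, for $0\le i\le t$;
* the *guards* $\pm3De_3$, and $\pm(D+2)e_l$ for $l\ne3$.

The *moving centers* are $u_{i,y}=u((2i-1)\delta,y)$ and $v_j=v((2j-1)\delta)$, for $1\le i,j\le t$ and $y\in Y$. The *gain* of a moving center $c$ is $g_c=(f_B-\phi_c)_+$, and its *region* is the set where $g_c>0$. Given $i$ and $j$, write $\bar x_1=x_1-(2i-1)\delta$ and $\bar x_2=x_2-(2j-1)\delta$.

**Lemma 4.1.** *All regions lie within $O(D)$ of the origin. The region of $u_{i,y}$ satisfies $|\bar x_1|<\delta$, and that of $v_j$ satisfies $|\bar x_2|\le\delta/2$. Their intersection lies in $[-2,2]^d$.*

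*Proof.* The convex hull of the guards contains a ball of radius $\Omega(D)$ around each moving center $c$. So for any $x$, some guard $b$ has $\langle x-c,b-c\rangle=\Omega(D\|x-c\|)$. In the region of $c$, this inner product is at most $\|b-c\|^2/2=O(D^2)$. This proves the first claim.

At such points, the shift by $y$ changes squared distances by at most $\delta^2/10$. Comparing a moving center with its two fixed neighbors gives the second claim.

In the intersection, we thus have $x_1,x_2\in[0,1]$. Comparing $u_{i,y}$ with $v(0)$, and $v_j$ with $u(0,0)$, gives $|x_3|\le1/D$. Comparing $v_j$ with the guards then gives $2(D+2)|x_l|\le4D+7$ for $l\ge4$. ∎

Define the *overlaps* $G_{i,y,j}=\min\{g_{u_{i,y}},g_{v_j}\}$. A set of centers is *legal* if it has the form $C=B\cup\{u_{1,y_1},\dots,u_{t,y_t}\}\cup\{v_j:j\in J\}$. Within each of the two families the regions are disjoint, so
$$f_C=f_B-\sum_ig_{u_{i,y_i}}-\sum_{j\in J}g_{v_j}+\sum_i\sum_{j\in J}G_{i,y_i,j}.\tag{2}$$

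Let $Z$ be a matrix with rows $Z_y\in\mathbb R^t$, for $y\in Y$. Its *width* and *spread* are
$$\operatorname{wd}(Z)=\mathbb E_\zeta\max_y\langle\zeta,Z_y\rangle,\qquad \operatorname{sp}(Z)=\min_{\mathcal Z\subset\mathbb R^t,\ |\mathcal Z|\le2^t}\ \frac1{|Y|}\sum_y\operatorname{dist}_{\ell_1}(Z_y,\mathcal Z),$$
where $\zeta$ is uniform in $\{\pm1\}^t$. The width is a seminorm.

**Lemma 4.2.** *(i) Let $\mu$ be a finitely supported signed measure, and let $Z^i_{y,j}=\int G_{i,y,j}\,d\mu$. There are legal sets $C,C'$ with $\int(f_C-f_{C'})\,d\mu\ge\sum_i\operatorname{wd}(Z^i)$.*

*(ii) Every $Z$ satisfies $\operatorname{sp}(Z)\le2\operatorname{wd}(Z)$.*

*Proof.* (i) Given $\zeta$, let $y_i$ maximize $\langle\zeta,Z^i_y\rangle$, and use these values in both sets. Take $J=\{j:\zeta_j=1\}$ in $C$, and its complement in $C'$. Average (2) over $\zeta$. The terms $g_{u_{i,y_i}}$ cancel, and the terms $g_{v_j}$ have mean zero.

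(ii) Let $r>\operatorname{wd}(Z)$, let $B_1$ be the unit $\ell_1$ ball, and let $\mathcal K=\operatorname{conv}\{Z_y\}+rB_1$. Take the Minkowski average of the $2^t$ coordinate reflections of $\mathcal K$. Its support function equals $\operatorname{wd}(Z)+r$ at every sign vector, so it lies in $2rB_1$. By the Brunn–Minkowski inequality, $\operatorname{vol}\mathcal K\le2^t\operatorname{vol}(rB_1)$. Hence a maximal $2r$-separated set of rows has at most $2^t$ members. ∎

### 4.2 Two properties of the overlaps

Let $\Delta G(x)=G(x+se_3)-G(x)$, and put $H_{i,y,j}=\Delta^{d+2}G_{i,y,j}$.

A *placement* is a map $\omega(x)=\gamma Ux+b$, with $\gamma\in[1,2]$, $U$ orthogonal and $\|b\|\le d$. Write $H^\omega=H\circ\omega^{-1}$. In a *random* placement, $\gamma$, $U$ and $b\in[0,1]^d$ are uniform and independent.

**Lemma 4.3.** *For $H=H_{i,y,j}$ and every $\psi\in L_2(\mathbb R^d)$, we have $\mathbb E_\omega\langle\psi,H^\omega\rangle^2=O(\varsigma^2h^{2d}\|\psi\|_2^2)$.*

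*Proof.* The lines parallel to $e_3$ that meet the support of $G=G_{i,y,j}$ have cross-section $O(\delta^2)$. Along such a line, the nearest fixed center in each of the two rows does not change. So $G$ has $O(1)$ smooth pieces there, with first derivative $O(D^{z-1})$ and second derivative $O(1)$. Thus $\Delta^2G$ is $O(D^{z-1}s)$ on $O(1)$ intervals of length $2s$, and $O(s^2)$ on the rest of its bounded support. This gives
$$\|\Delta^2G\|_2^2=O(D^{2z-2}s^3\delta^2)=O(\varsigma^2h^d).$$

Bound the average over $b$ by the integral over $\mathbb R^d$. Plancherel's theorem yields
$$\mathbb E_\omega\langle\psi,H^\omega\rangle^2=O(1)\int|\hat\psi(\xi)|^2\ \mathbb E_{\gamma,U}|\hat H(\gamma U^{T}\xi)|^2\,d\xi .$$
The point $\gamma U^T\xi$ has density $O(\|\xi\|^{-d})$ on the shell of radii $\|\xi\|$ and $2\|\xi\|$. On this shell, $|\hat H|=O(\min\{1,s\|\xi\|\}^d)\,|\widehat{\Delta^2G}|$. The inner expectation is therefore $O(s^d\|\Delta^2G\|_2^2)$ for every $\xi\ne0$. ∎

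**Lemma 4.4.** *Let $y>y'$. There is a parallelepiped of volume $\Omega(s\delta^2)$ and inradius $\Omega(s)$ on which $H_{i,y,j}-H_{i,y',j}$ has constant sign and magnitude $\Omega(D^{z-1}s)$. These constants do not depend on $\Gamma$.*

*Proof.* The function $\kappa_y(x)=\|x-u_{i,y}\|^2-\|x-v_j\|^2$ is affine. Its derivative along $e_3$ is $-4D-2y$, and its other partial derivatives have magnitude at most $2$. Consider the parallelepiped
$$|\bar x_1|,|\bar x_2|\le\delta/4,\qquad |x_l|\le1\ \ (l\ge4),\qquad Ds\le\kappa_y(x)\le2Ds .$$
It has the stated volume and inradius. Fix $x$ in it, and consider the points $x+rse_3$ for $r=0,\dots,d+2$. Their third coordinates have magnitude at most $1/D$.

At each of these points, the squared distances to $u_{i,0}$, $u_{i,y}$, $u_{i,y'}$ and $v_j$ agree up to $O(D2^ts)$. The squared distance to any fixed center exceeds one of them by at least $\delta^2/2$. So both overlaps have the form $f_B-\max\{\phi_u,\phi_{v_j}\}$, and $f_B$ cancels in their difference.

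Moreover, $\kappa_y-\kappa_{y'}\ge D(y-y')\ge2Ds$ at these points. For $r\ge1$, both $\kappa_y$ and $\kappa_{y'}$ are negative, so the overlaps agree. For $r=0$, we have $\kappa_{y'}\le0<\kappa_y$. There the overlaps differ by $\phi_{u_{i,y}}(x)-\phi_{v_j}(x)=\Omega(D^{z-1}s)$. ∎

### 4.3 A hard block

Let $X=h\mathbb Z^d\cap[-6d,6d]^d$ and $N=|X|=\Theta(h^{-d})$. This cube contains the support of every placed overlap.

**Lemma 4.5.** *There are a constant $\eta>0$ and weights $w\in[1,2]^X$ with the following property. Let $S$ be a weighted set in $[-6d,6d]^d$, with at most $\eta N$ points and total weight at most $16N$. Then for some placement $\omega$, the matrices $Z^i_{y,j}=\int G^\omega_{i,y,j}\,d(w-S)$ satisfy $\sum_i\operatorname{wd}(Z^i)=\Omega(t^2\varsigma)$.*

*Proof.* Let $\chi$ be a fixed smooth, even probability density on the unit ball, rescaled to radius $h$. For $\psi\in L_2$, define
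$$\Psi(\psi)=\frac1{t\varsigma}\ \mathbb E_{\omega,i}\ \operatorname{sp}\Bigl(\bigl(\langle\psi,H^\omega_{i,y,j}\rangle\bigr)_{y,j}\Bigr),$$
where $i$ is uniform. The spread changes by at most the average $\ell_1$ change of a row. So Lemma 4.3 gives
$$|\Psi(\psi)-\Psi(\psi')|=O(h^d\|\psi-\psi'\|_2).\tag{3}$$

*A fixed competitor.* Fix $\psi_0\in L_2$, choose $w$ uniformly at random, and let $\psi=w*\chi-\psi_0$. Fix $\omega$, $i$ and two rows $y>y'$ of the matrix above.

Each of the $t$ entries of their difference is an affine function of $w$. These entries depend on disjoint sets of weights, because the slabs of Lemma 4.1 for different $j$ are $\delta$ apart. For large $\Gamma$, the placed parallelepiped of Lemma 4.4 contains $\Omega(s\delta^2h^{-d})$ grid points together with their balls of radius $h$. So each entry has a coefficient vector of norm $\Omega(\varsigma)$, and by (F2) it has density $O(1/\varsigma)$.

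An $\ell_1$ ball of radius $ct\varsigma$ has volume at most $(2ec\varsigma)^t$. For a small constant $c$, the two rows are therefore within $ct\varsigma$ of each other with probability at most $16^{-t}$. Hence, with probability at least $1/2$, all $2^{t+1}$ rows are pairwise farther apart than this. In that event, half of them are at distance at least $ct\varsigma/2$ from any given $2^t$ points. Thus $\mathbb E_w\Psi(\psi)\ge c/8$.

By (3), $\Psi(\psi)$ is an $O(N^{-1/2})$-Lipschitz function of $w$. So (F1) gives
$$\Pr_w\bigl[\Psi(w*\chi-\psi_0)<c/16\bigr]\le e^{-\Omega(N)}.\tag{4}$$

*All competitors.* Rescale for a moment so that $h=1$. The function $S*\chi$ vanishes outside $O(\eta N)$ of the $O(N)$ relevant grid cubes. On each of these, its $C^{2d}$ norm is at most a positive integer $W$, and these integers can be chosen to sum to $O(N)$.

There are $e^{O(\eta N\log(1/\eta))}$ choices of the cubes and the integers. For each choice, Cauchy–Schwarz gives $\sum\sqrt W=O(\sqrt\eta N)$. Apply (F3) on each cube. We obtain $e^{O(\sqrt\eta N)}$ functions $\psi_0$ such that every $S*\chi$ is within $O(\sqrt{\eta N})$ of one of them in $L_2$. In the original scale, this distance is $O(\sqrt\eta\,h^{-d})$.

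For small $\eta$, a union bound in (4), followed by (3), gives a single $w$ with $\Psi((w-S)*\chi)\ge c/32$ for all $S$.

*Returning to the overlaps.* By Lemma 4.2(ii), for some $\omega$ the matrices with entries $\int(H^\omega_{i,y,j}*\chi)\,d(w-S)$ have total width $\Omega(t^2\varsigma)$. Now $H^\omega*\chi$ is a combination of translates of $G^\omega$ by $O(s)$. Its coefficients have total variation at most $2^{d+2}$, and do not depend on $i,y,j$. Since the total width is a seminorm, one of the translated placements has the claimed property. ∎

### 4.4 Combining the blocks

Choose the parameters as follows:

* for $k$-means, $D=10\sqrt t$ and $q=1$;
* for $k$-median, $D=10$ and $q=\lceil t^{d/(d+1)}\rceil$.

Assume $k\ge(4d+12)t$. The input $P$ consists of $n_1=\lfloor k/(2q)\rfloor$ translates of the block $(X,w)$, at mutual distances much larger than $D$.

**Lemma 4.6.** *If $P$ has a $(k,\varepsilon)$-coreset with at most $\eta Nn_1/4$ points, then $\varepsilon=\Omega\bigl((t/D)\,h^{(d+3)/2}\bigr)$.*

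*Proof.* A center tending to infinity shows that the coreset has total weight at most $4Nn_1$. So in at least half of the blocks, the part of the coreset inside the block's cube satisfies the hypotheses of Lemma 4.5. Select $n_2=\lfloor k/((4d+12)t)\rfloor\le n_1/2$ of these blocks.

In each selected block, use a legal set in the placement given by Lemma 4.5. It has at most $(2d+6)t$ centers. In every other block, fix at most $q$ centers that come within $O(q^{-1/d})$ of all its points. Such a query has at most $k$ centers. By the choice of $D$ and $q$, its price on $P$ is
$$O\bigl(N(n_2D^z+n_1q^{-z/d})\bigr)=O(Nn_2D^z).$$

By Lemma 4.1, the regions of each block are far from all centers of the other blocks. So the effects of the moving centers add up over the blocks. A placement multiplies each overlap by $\gamma^z\ge1$. Lemmas 4.2(i) and 4.5 now give two queries whose signed errors differ by $\Omega(n_2t^2\varsigma)$. Dividing by the price proves the lemma. ∎

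**Theorem 4.7.** *There is a constant $k_0$ such that the following holds for all $k\ge k_0$, with $\lambda=\min\{k,L\}$. For some input in $\mathbb R^d$, every $k$-means $(k,\varepsilon)$-coreset has $\Omega(\Phi(\lambda))$ points. For some input, every $k$-median $(k,\varepsilon)$-coreset has $\Omega(\Phi(\lambda^{(d-1)/(d+1)}))$ points.*

*Proof.* A coreset of $k+1$ distinct points has more than $k$ points, since otherwise some query has price zero on it. So we may assume that $\varepsilon$ is below a small constant.

Let $t=\lfloor c\lambda\rfloor\ge1$ for a small constant $c$. Define $h$ by $(t/D)h^{(d+3)/2}=c'\varepsilon$, where $c'$ is large enough to violate the conclusion of Lemma 4.6. Since $t\le cL$, we have $h\le c_08^{-t}$. Every coreset therefore has
$$\Omega(n_1N)=\Omega\Bigl(\frac kq\Bigl(\frac t{D\varepsilon}\Bigr)^{2d/(d+3)}\Bigr)$$
points. Substituting $D$ and $q$ gives the two bounds. ∎

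If $L\le k<k_0$, then $\Phi(L)=O(1)$. Theorems 3.7 and 4.7 thus give our main result.

**Theorem 4.8 (Optimal $k$-means coresets).** *For every fixed $d\ge3$, all $0<\varepsilon\le1/2$ and all $k\ge\log_2(1/\varepsilon)$, the worst-case size of a smallest $k$-means $(k,\varepsilon)$-coreset in $\mathbb R^d$ is*
$$\Theta\Bigl(k\,\bigl(\varepsilon^{-2}\log(1/\varepsilon)\bigr)^{d/(d+3)}\Bigr).$$

## 5 Smaller Coresets for Few Centers

We return to the construction and notation of Section 3, with $k\ge2$. The sparse case already has error $O(\sigma K)$, so only dense cells are considered here. We now constrain the walk on individual Voronoi facets.

Let $c(q)$ be the center nearest to $q$. Following a segment $e=qp$ through the Voronoi diagram gives the telescoping identity
$$\operatorname{rem}g(e)=S(e)-\sum_FA_F(e),\qquad S(e)=\operatorname{rem}(\phi_{c(q)}-\phi_{a_Q})(e).\tag{5}$$
Here $F$ ranges over the facets. If $F$ separates $c$ from $c'$ and crosses $e$, then $A_F(e)=|\phi_c(p)-\phi_{c'}(p)|$. Otherwise $A_F(e)=0$.

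In local units, a nonzero $A_F(e)$ is the distance from $p$ to the hyperplane of $F$, multiplied by a *slope*. The slope is $2\|c-c'\|$ for $z=2$, and $2\|c-c'\|/(\|p-c\|+\|p-c'\|)$ for $z=1$. It is always $O(\Lambda_Q^{z-1})$. If $d(c,Q)\ge1$, it is also $O(\|c-c'\|)$.

### 5.1 Envelopes

Work in the local units of a cell $Q$. Two hyperplanes are *close* if their unit normals, and their signed distances from $o_Q$, differ by at most $h$. We define three kinds of *envelopes*, which vanish on the segments of other cells.

* For a hyperplane $H$, let $E_{Q,H}(e)$ be the supremum of $d(p,H')$ over the hyperplanes $H'$ that are close to $H$ and cross $e$ (and $0$ if there are none).
* For a point $c$, let $E_{Q,c}(e)$ be the supremum of $\operatorname{rem}\|\cdot-c'\|(e)$ over $\|c'-c\|\le h$.
* Let $E_Q(e)=|e|^2$.

**Lemma 5.1.** *Each of these envelopes has norm $O(\sigma)$.*

*Proof.* Let $M$ be a hyperplane or a point. Let $e_\perp$ be the component of $e$ orthogonal to $M$, and let $r\ge h$. For a large constant $c_2$, the map
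$$x\mapsto\frac{x-\operatorname{proj}_Mx}{\max\{d(x,M),\,c_2r\}}$$
is the gradient of a convex $1$-Lipschitz function. Lemma 3.3 applied to it gives
$$\sum_{e:\ d(q,M)\le r}\pi_e|e_\perp|^2=O(Nh^2r).\tag{6}$$

The first envelope is at most $|e_\perp|+O(h^2)$, and vanishes unless $d(q,H)=O(h)$. The second is $O(|e|\min\{1,h/\|q-c\|\})$, and we sum (6) over dyadic values of $r$. The third is $O(h^2)$. In each case $\sum_e\pi_eE(e)^2=O(Nh^3)$, and (1) applies. ∎

For each cell we list $E_Q$ and $O(N)$ further envelopes. They come from a net of the hyperplanes meeting $Q$, and from an $h$-net of the points within distance $1$ of $Q$.

We also need envelopes spanning several cells. Put $T=200k^3$. Let $Q_0$ be a cell with $N_0$ light points. Its *neighbors* are the cells that have at most $N_0$ light points, have diameter within a factor $O(T^2)$ of $s_{Q_0}$, and lie within $O(T^3s_{Q_0})$ of $Q_0$. There are $k^{O(1)}$ neighbors, including $Q_0$ itself.

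Choose $N_0k^{O(1)}$ hyperplanes so that every hyperplane meeting $Q_0$ is close to one of them in all neighbors simultaneously. For each chosen $H$, list the *joint envelope* $\sum_QE_{Q,H}$, summed over the neighbors. Its norm is $k^{O(1)}\sigma$. Altogether, we have listed $nk^{O(1)}$ envelopes.

Every function used below is semialgebraic in the data $(q,p,o_Q,s_Q,a_Q)$ of a segment, with $O(k)$ parameters and $k^{O(1)}$ conditions of constant complexity. By (F4), these functions and their scalar multiples form a class of pseudo-dimension $\nu=O(k\log k)$. Those defined by a single simplex of a facet form a class with $\nu=O(1)$.

For each listed $E$, each of the two classes, and each $i\ge1$, take a $2^{-i}\|E\|$-net $\mathcal N_i$ of the members bounded by $E$. Apply Lemma 3.4 to all elements of $\mathcal N_i$ and of $\mathcal N_{i+1}-\mathcal N_i$, with thresholds $O(\sqrt{\nu i+\log k})$. Suppose a member $R$ satisfies $|R|\le bE$. Summing along the successive approximations of $R/b$ gives, for every $i\ge1$,
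$$|\Xi(R)|=O\bigl(\sqrt{\nu i+\log k}\bigr)\bigl(\|R\|+2^{-i}b\|E\|\bigr).\tag{7}$$
For an envelope of a single cell, the choice $i=1$ yields
$$|\Xi(R)|=O\bigl(b\,\sigma\sqrt{k\log k}\bigr).\tag{8}$$

### 5.2 Proof of Correctness

**The term $S$.** It vanishes for $z=2$, so let $z=1$. On a quiet cell, $|S|\le O(\theta_Q)E_Q$. On any other cell, $\operatorname{rem}\phi_{a_Q}$ has norm $O(\sigma)$ and is annihilated by $\Xi$. Split the remaining part of $S$ according to $c(q)$. This gives $t_Q$ functions bounded by point envelopes and one bounded by $E_Q$, all with disjoint supports. By (8) and Lemma 3.5,
$$|\Xi(S)|=O\bigl(\sqrt{k\log k}\,\sigma K\bigr),\qquad\|S\|^2=O(K\sigma^2).$$
Together with (5) and Lemma 3.6, this shows for both values of $z$ that
$$\Bigl\|\sum_FA_F\Bigr\|^2=O(K\sigma^2).\tag{9}$$

**Minor cells.** Let $F$ separate $c$ from $c'$, and put $r=\|c-c'\|+\rho(c)$. A cell meeting $F$ is *major* for $F$ if $\|o_Q-c\|<Ts_Q$ and $s_Q<Tr$. Otherwise it is *minor*.

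If $\|o_Q-c\|\ge Ts_Q$, then $\Lambda_Q\ge T/2$, and the slope is $O(\alpha_Q/T)$. If $s_Q\ge Tr$, then $d(c,Q)\ge s_Q$, and the slope is $O(r/s_Q)$. For a cell that is not quiet, this is again $O(\alpha_Q/T)$. The quiet cells meeting $F$ lie within $O(s_Q)$ of $c$, so their slopes are bounded by a geometric series with sum $O(1/T)$.

Hence the slopes of $F$ in its minor cells sum to $O(K/T)$. There are at most $k^2$ facets. By (8), all minor cells together contribute $O(\sigma K)$.

**Major cells.** A major cell has $\Lambda_Q=O(T)$ and $r=O(Ts_Q)$. So all major cells of $F$ are neighbors of the one with the most light points. On these cells, $A_F$ is bounded by $O(T)$ times a listed joint envelope.

For $d\le4$, partition the facets, inside a large bounding simplex, into $O(k^{\lceil d/2\rceil})=O(k^2)$ relatively open simplices. Such a partition comes from the upper bound theorem and the bottom-vertex triangulation [Mat02]. For $d\ge5$, leave the facets whole.

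In either case, restricting to major cells gives $O(k^2)$ nonnegative functions $R$, whose sum is at most $\sum_FA_F$. Nonnegativity and (9) imply $\sum\|R\|^2=O(K\sigma^2)$. By Cauchy–Schwarz, $\sum\|R\|=O(k\sqrt K\sigma)$. Apply (7) with $i$ a large multiple of $\log k$. Since $K\ge k$,
$$\sum_R|\Xi(R)|=O\bigl(\sqrt{\nu\log k}\cdot k\sqrt K\sigma\bigr)=O\bigl(\sqrt{k\nu\log k}\,\sigma K\bigr).$$
Here $\nu=O(1)$ for $d\le4$, and $\nu=O(k\log k)$ otherwise. Observation 3.1 now gives the following.

**Theorem 5.2 (Few centers).** *Let $k\ge2$. For $k$-median and for $k$-means, every weighted set in $\mathbb R^d$ has a $(k,\varepsilon)$-coreset consisting of $O(\Phi(k\log k))$ of its points if $d\in\{3,4\}$, and of $O(\Phi(k^2\log^2k))$ of its points if $d\ge5$.*

Together with Theorem 4.7, this shows that for every constant $k\ge k_0$ the optimal size for both problems is $\Theta(\varepsilon^{-2d/(d+3)})$.

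## 6 Conclusions

In every fixed dimension $d\ge3$, the number of coreset points needed per center grows polynomially with $k$ at first. For $k$-means, it has reached its maximum, of order $(\varepsilon^{-2}\log(1/\varepsilon))^{d/(d+3)}$, by the time $k=\log(1/\varepsilon)$. We leave the following questions open.

1. For $k$-median with $k\ge L$, the optimal size lies between $\Phi(L^{(d-1)/(d+1)})$ and $\Phi(L)$. What is the right power of $L$?
2. What is the exact dependence on $k$ when $k<L$? For $k$-means in $\mathbb R^3$, the size lies between $k^{3/2}/\varepsilon$ and $k^{3/2}\sqrt{\log k}/\varepsilon$.
3. Our theorems concern size only. Can coresets of the optimal size be computed in near-linear time?
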